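\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}^{\times}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
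\newcommand{\fz}{\mathfrak{z}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\env}{\underline{\mathrm{DCob}}_{\,\alpha}}

\title[Finitely generated Grothendieck rings]{Symmetric tensor categories with finitely generated Grothendieck rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify symmetric tensor categories of characteristic zero whose Grothendieck ring is finitely generated, with no assumption on growth. In characteristic $p$ we show that Frobenius exact categories with this property fiber over the Verlinde category. The results apply to tensor envelopes of topological theories in any dimension.
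\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $\kk$ is algebraically closed. A \emph{tensor category} is a $\kk$-linear abelian rigid symmetric monoidal category $\cC$ with $\End(\mathbf 1)=\kk$ and with objects of finite length. Its Grothendieck ring is denoted $K(\cC)$.

The universal construction turns a multiplicative invariant $\alpha$ of closed manifolds into a rigid symmetric monoidal category $\env$, a tensor envelope of $\alpha$. Khovanov, Ostrik and Kononov~\cite{KOK} found all invariants of surfaces with a semisimple envelope. In characteristic zero some of these envelopes are representation categories of supergroups. The others involve the Deligne categories $\Rep(S_t)$ and $\Rep(O_t)$, which come from no supergroup. In higher dimensions there is no list of envelopes, and one needs general criteria to tell the two kinds apart.

The basic criterion is due to Deligne~\cite{De}. A tensor category has \emph{moderate growth} if the length of $X^{\otimes n}$ grows at most exponentially for each object $X$. In characteristic zero this holds iff each object is killed by a Schur functor, and iff $\cC$ is \emph{super-Tannakian}. The latter means $\cC\cong\Rep(G,z)$, the category of those representations of an affine supergroup $G$ on which a given element $z$ acts by parity. Coulembier, Etingof and Ostrik~\cite{CEO} proved the analogue in characteristic $p$: a Frobenius exact tensor category of moderate growth has a tensor functor to the Verlinde category $\Ver_p$. Semisimple categories are Frobenius exact.

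Growth depends on the basis of simple objects in $K(\cC)$, and finite generation of the abstract ring does not visibly bound it. For instance, the rules $xL_n=L_{n+1}+b_nL_n+L_{n-1}$ describe a basis of $\Z[x]$, however fast the $b_n$ grow. We show that for tensor categories finite generation does force moderate growth, and in characteristic zero it forces much more.

\begin{theorem}\label{thm_zero}
For a tensor category $\cC$ of characteristic zero the following are equivalent.
\begin{enumerate}
\item $K(\cC)$ is a finitely generated ring.
\item The semisimple objects of $\cC$ are closed under tensor products and form a category $\Rep(G,z)$, for a linearly reductive algebraic supergroup $G$.
\end{enumerate}
In this case $\cC$ is super-Tannakian and $K(\cC)$ is isomorphic to the representation ring of a compact Lie group.
\end{theorem}

\begin{theorem}\label{thm_p}
A Frobenius exact tensor category of characteristic $p>0$ with a finitely generated Grothendieck ring has moderate growth and admits a tensor functor to $\Ver_p$.
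\end{theorem}

We do not know whether moderate growth still follows without Frobenius exactness. The table compares the two finiteness conditions in characteristic zero.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Category & Moderate growth & $K$ finitely generated\\
\hline
$\Rep(G)$, $G$ an algebraic group & yes & yes\\
$\Rep(OSp(1|2m))$ & yes & yes\\
$\Rep(GL(1|1))$ & yes & no\\
$\Rep(S_t)$, $\Rep(O_t)$, $t\notin\Z$ & no & no\\
\hline
\end{tabular}
\end{center}

\vspace{0.07in}

As in~\cite{KOK}, finiteness is converted into rationality of a generating function. In characteristic zero the function is $\sum_n[\Lambda^nX]T^n$, and we prove it rational on each component of $\Spec K(\cC)$. This makes $[X]$ Schur-finite in the sense of Mazza and Weibel~\cite{MW}. The argument is arithmetic and rests on the congruences $\psi^p(x)\equiv x^p$ for the Adams operations.

Borger and de Smit~\cite{BdS} described reduced $\lambda$-rings of finite rank, and we use both their result and their method. Clauwens~\cite{Cl} treated the ring $\Z[x]$. Borger~\cite{Bo} predicted a toric uniformization of all $\Lambda$-schemes of finite type. We need an affine statement of that kind, with a twisted congruence allowed at one prime. Knowing no published proof, we give one in Sections~\ref{sec_charts} and~\ref{sec_all}. Ji, Xie and Zhang~\cite{JXZ} obtain a related uniformization for regular endomorphisms of affine space with dense cyclotomic preperiodic points. We have no such control at infinity. Our local coordinates go back to Dwork and Lubin--Tate, see also~\cite{Mo}. The passage from backward orbits to Fontaine's rings follows an idea used by Berger~\cite{Be}, and the algebraicity criterion is that of the Chudnovskys and Andr\'e~\cite{An}. Grothendieck rings of basic classical Lie superalgebras are computed in~\cite{SV}.

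The paper is organized as follows.
\begin{itemize}
\item Section~\ref{sec_adams} introduces Adams rings, states the rationality theorem (Theorem~\ref{thm_rat}), and constructs cyclotomic points.
\item Section~\ref{sec_charts} identifies almost all Adams operations with power maps on a torus.
\item Section~\ref{sec_all} deals with the remaining primes and proves rationality.
\item Section~\ref{sec_cat} proves Theorems~\ref{thm_zero} and~\ref{thm_p}. Finite generation is used there a second time, to show that tensor products of simple objects are semisimple.
\item Section~\ref{sec_env} returns to topological theories.
\end{itemize}

\section{Adams operations}\label{sec_adams}

\subsection{Adams rings}

\begin{definition}
An \emph{Adams ring} is a finitely generated torsion-free commutative ring $R$ with commuting ring endomorphisms $\psi^p$, one for each prime, such that
\[
\psi^p(x)\equiv x^p \pmod{\pi_pR}.
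\]
Here $\pi_p=p$, with at most one \emph{exceptional} prime. If $p$ is exceptional, then $R$ is a $\Z[\zeta_p]$-algebra, $\psi^p$ fixes $\zeta_p$, and $\pi_p=1-\zeta_p$. Operations $\psi^n$ are defined by $\psi^{mn}=\psi^m\psi^n$.
\end{definition}

Without an exceptional prime this is just a finitely generated torsion-free $\lambda$-ring.

\begin{theorem}\label{thm_rat}
Let $R$ be an Adams ring whose additive group is free, $P$ a minimal prime of $R$, and $x\in R$. There are finitely many elements $a_i,b_j$ of a field containing $R/P$ such that, in this field,
\begin{equation}\label{eq_rat}
\psi^n(x)=\sum_i a_i^n-\sum_j b_j^n
\end{equation}
for all $n\ge1$ not divisible by the exceptional prime.
\end{theorem}

Freeness is needed: take $\Z[\frac12][z]$ with $\psi^2=\mathrm{id}$ and $\psi^p(z)=z^p$ for odd $p$.

\subsection{Grothendieck rings}\label{subsec_K}

Identify the roots of unity of $\kk$ with complex ones. An automorphism $g$ of an object $Y$, of finite order invertible in $\kk$, has a character value $\sum_\omega\omega[Y_\omega]$, where $Y_\omega$ are its eigenobjects. For $n$ invertible in $\kk$ let $\psi^n[X]\in K(\cC)$ be the character value of an $n$-cycle on $X^{\otimes n}$. These are the usual Adams operations. They are ring endomorphisms, $\psi^{mn}=\psi^m\psi^n$, and $\psi^\ell(x)\equiv x^\ell$ modulo $\ell$ for a prime $\ell$. Writing Schur functions as polynomials in power sums, we have
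\begin{equation}\label{eq_schur}
[S_\lambda X]=s_\lambda(\psi^1[X],\psi^2[X],\dots).
\end{equation}
In characteristic $p$ we use (\ref{eq_schur}) only for $p$-cores $\lambda$. The Specht module is then projective, $s_\lambda$ involves only power sums of degree prime to $p$, and (\ref{eq_schur}) is Brauer's orthogonality relation.

Assume $K(\cC)$ is finitely generated. In characteristic zero it is an Adams ring.

In characteristic $p$, let $\cC$ be Frobenius exact. This means that the Frobenius-semilinear symmetric monoidal functor
\[
\Fr:\cC\longrightarrow\cC\boxtimes\Ver_p,\qquad \Fr(X)=\bigoplus_{i=1}^{p-1}\Fr_i(X)\boxtimes L_i
\]
of~\cite{EO1} is exact. The object $\Fr_i(X)$ records the Jordan blocks of size $i$ of a $p$-cycle on $X^{\otimes p}$, so $[X]^p\equiv\sum_i i[\Fr_iX]$ modulo $p$. Let $\zeta=\zeta_p$ and $R=K(\cC)\otimes\Z[\zeta]$. Set $\psi^\ell(\zeta)=\zeta^\ell$ for $\ell\ne p$, and
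\[
\psi^p(\zeta)=\zeta,\qquad \psi^p[X]=\sum_i[\Fr_iX]\,(\zeta^{i-1}+\zeta^{i-3}+\dots+\zeta^{1-i}).
\]
The category $\Ver_p$ is a quotient of the category of tilting $SL_2$-modules, and the last factor is the character of $L_i$ at $\mathrm{diag}(\zeta,\zeta^{-1})$. This evaluation is a ring map $K(\Ver_p)\to\Z[\zeta]$ commuting with each $\psi^\ell$. The functor $\Fr$ commutes with $\psi^\ell$ too. Hence $R$ is an Adams ring with exceptional prime $p$. In both cases the additive group is free.

\subsection{Torsion points}

Let $R$ be an Adams ring and $\cX=\Spec R$. A point $y$ is a ring map out of $R$, and $\psi^ny:=y\circ\psi^n$. For $b\in\Zh$ let $\sigma_b\in\Gal(\Qab/\Q)$ raise roots of unity to the power $b$. We also write $\sigma_\ell$ for the Frobenius element of an unramified prime $\ell$. Let $b_p\in\Zh$ have component $1$ at $p$ and component $p$ at all other primes. Fix embeddings $\overline\Q\subset\C_p$, and let $\fo\subset\C_p$ be the ring of integers.

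Call $y\in\cX(\overline\Q)$ a \emph{torsion point} if the set of all $\psi^ny$ is finite. The first lemma is taken from~\cite{BdS}.

\begin{lemma}\label{lem_ab}
A torsion point $y$ is defined over $\Qab$, and $\psi^\ell y=\sigma_\ell y$ for almost all primes $\ell$.
\end{lemma}

\begin{proof}
Include $y$ in a finite set stable under the Galois group and all $\psi^n$. Modulo almost every prime of their field of definition these points are integral and distinct. The Frobenius element of such a prime over $\ell$ acts on them as $\psi^\ell$. So Frobenius elements commute. Now apply the Chebotarev and Kronecker--Weber theorems.
\end{proof}

\begin{lemma}\label{lem_teich}
(a) A point $y\in\cX(\fo)$ with a finite orbit under $\psi^p$ is a torsion point.

(b) If the reduction of $y\in\cX(\fo)$ is defined over $\F_{p^m}$, then $\psi^{p^{mk}}y$ converges, as $k\to\infty$, to a torsion point $\tau$ with the same reduction. It is unramified over $\Q_p(y(\pi_p))$, and $\psi^p\tau=\sigma_{b_p}\tau$.
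\end{lemma}

We call $\tau$ a \emph{Teichm\"uller point} at $p$.

\begin{proof}
(a) For some $i<j$ the point $y$ factors through the quotient $R'$ of $R$ by all $\psi^{p^j}x-\psi^{p^i}x$. The ring $R'/\pi_p$ is finite, hence so is $R'/p$. Thus $R'$ has finitely many points in $\fo$, and all $\psi^n$ preserve this set. The finitely generated domain $y(R)$ has a finite nonempty fiber at $p$, so it is algebraic over $\Z$.

(b) Suppose two points agree on $\pi_p$ and are at distance $\delta<1$. Their images under $\psi^p$ are at distance at most $\max(\delta^p,|\pi_p|\delta)$. So the limit $\tau$ exists, and it is the only fixed point of $\psi^{p^m}$ with the given reduction and the given value on $\pi_p$. The other claims follow from (a) and this uniqueness.
\end{proof}

\begin{lemma}\label{lem_fin}
Let $H\subset\Zh$ be an open subgroup and $W$ the Witt ring of $\overline\F_\ell$. A continuous homomorphism $H\to GL_d(W)$ sends elements with trivial $\ell$-component to elements of finite order.
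\end{lemma}

\begin{proof}
The congruence subgroup of level $\ell^2$ is torsion-free, and its compact subgroups are pro-$\ell$. Its preimage contains an open subgroup $\prod_rH_r$, with $H_r\subset\Z_r^\times$. For $r\ne\ell$ the image of $H_r$ is finite, hence trivial.
\end{proof}

\section{Laurent polynomial charts}\label{sec_charts}

Denote by $[n]$ the endomorphism of a group algebra that raises group elements to the $n$-th power. Galois automorphisms act on the coefficients.

\begin{theorem}\label{thm_chart}
Let $R$ be a finitely generated domain of characteristic zero and transcendence degree $d$, with commuting Frobenius lifts $\psi^\ell$ for almost all primes $\ell$. There are a cyclotomic field $E$ and an injective homomorphism $\beta:R\to E[z_1^{\pm1},\dots,z_d^{\pm1}]$ such that
\begin{equation}\label{eq_chart}
\beta\circ\psi^\ell=\sigma_\ell\,[\ell]\,\beta\quad\text{for almost all }\ell.
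\end{equation}
\end{theorem}

The proof occupies this section. Invert the missing primes $p$ and put $\psi^p=\mathrm{id}$ for them. Then $R$ is an Adams ring with no exceptional prime. We construct the $z_i$ as formal coordinates at one torsion point. The main step is to show that they are integral at almost all primes.

\subsection{Ordinary points}\label{subsec_ord}

Let $\ell$ be an odd prime and $y$ a Teichm\"uller point at $\ell$, with $\cX$ smooth over $\Z$ at the reduction $\bar y$. Let $W$ be the Witt ring of $\overline\F_\ell$ and $\rF$ its Frobenius. The completion of $R\otimes W$ at $\bar y$ is $\cO=W[[t_1,\dots,t_d]]$, where $I=(t_1,\dots,t_d)$ is the ideal of $y$. It carries the Frobenius lift $\varphi=\psi^\ell\otimes\rF$, and
\begin{equation}\label{eq_phiI}
\varphi(I)\subset I^\ell+\ell I.
\end{equation}
So $\Phi=\varphi/\ell$ acts semilinearly on $I/I^2$. Put
\[
\cG=\{z\in1+I:\ \varphi(z)=z^\ell\}.
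\]

Taking linear terms identifies $\cG$ with $(I/I^2)^{\Phi=1}$. Indeed, if $\varphi(z)-z^\ell\in I^n$ with $n\ge2$, then this error is $\ell e$ for some $e\in I^n$. A correction $h\in I^n/I^{n+1}$ has to solve $h-\varphi(h)/\ell=e$. There is a unique solution, since $\varphi$ is divisible by $\ell^n$ on $I^n/I^{n+1}$. By the slope decomposition,
\begin{equation}\label{eq_slope}
I/I^2=(\cG\otimes_{\Z_\ell}W)\oplus M,
\end{equation}
with $\Phi$ topologically nilpotent on $M$. Call $y$ \emph{ordinary} if $M=0$. Any $\psi^n$ that fixes $y$ acts $W$-linearly on $\cO$ and $\Z_\ell$-linearly on $\cG$.

\begin{lemma}\label{lem_ord}
Let $y$ be ordinary, with $\bar y$ defined over $\F_{\ell^f}$.

(a) The automorphism $1\otimes\rF^f$ of $\cG$ has finite order. Hence, for some $m\ge1$, the map $\psi^{\ell^m}$ fixes $y$ and acts on $I/I^2$ by the scalar $\ell^m$.

(b) There is $N$ such that, for $n\equiv1\pmod N$, the map $\psi^n$ fixes $y$ and acts trivially on $\cG/\cG^\ell$.
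\end{lemma}

\begin{proof}
If $z_i$ form a basis of $\cG$, then $z_i-1$ are coordinates on $\cO$. So each $\xi\in\Hom(\cG,\mu_{\ell^k})$ defines a point $y_\xi$, and $\psi^{\ell^k}y_\xi=\psi^{\ell^k}y$. These are torsion points by Lemma~\ref{lem_teich}. Lemma~\ref{lem_ab} with $k=1$ gives (b).

Let $H\subset\Zh$ be the stabilizer of $y$. For given $k$, an element of $H$ acts on the points $y_\xi$ as some $\psi^n$ fixing $y$, hence linearly in $\xi$. We get a continuous representation of $H$ on $\Hom(\cG,\Z_\ell(1))$. The element $b_\ell^f\in H$ comes from a local automorphism that equals $\rF^f$ on $W$ and fixes $\mu_{\ell^\infty}$. It therefore acts by $\xi\mapsto\xi\circ(1\otimes\rF^{-f})$. This has finite order by Lemma~\ref{lem_fin}. Finally, $\psi^{\ell^f}\otimes1=\varphi^f\circ(1\otimes\rF^{-f})$.
\end{proof}

\subsection{A base point and a lattice of units}

Fix an odd prime $q$ such that $\cX$ is smooth along a nonempty irreducible affine open set $U\subset\cX_{\F_q}$. On the formal completion of $\cX$ along $U$ we have the lift $\varphi=\psi^q$ and the operator $\Phi=\varphi^*/q$ on one-forms. Modulo $q$,
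\[
\Phi(dx)=x^{q-1}dx+\text{an exact form}.
\]
For local coordinates $x_i$, the Cartier operator $C$ takes $\Phi(dx_1)\wedge\dots\wedge\Phi(dx_d)$ to $dx_1\wedge\dots\wedge dx_d$. So the first form is nonzero. Shrinking $U$, we may assume that the linearization of $\Phi$ is invertible. Then the Teichm\"uller lifts of all points of $U$ are ordinary.

By~\cite[Proposition 4.1.1]{Ka}, the $\Phi$-fixed forms on \'etale covers make up a representation $\pi_1(U)\to GL_d(\Z_q)$. Frobenius elements have finite order in it, by Lemma~\ref{lem_ord}(a). Finite subgroups of $GL_d(\Z_q)$ embed in $GL_d(\F_q)$, so these orders are bounded. By Chebotarev's theorem the image $\Delta$ has finite exponent and is thus finite.

Let $\Ut\to U$ be the corresponding connected $\Delta$-cover. On its formal lift, the $\Z_q$-module $\TT$ of $\Phi$-fixed forms has rank $d$. Let $\kappa$ be the function field of $\Ut$, and $O$ the completed local ring of the lift at the generic point, so that $O/q=\kappa$.

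Choose a geometric point of $\Ut$, and let $y$ be the Teichm\"uller lift of its image in $U$. This \emph{base point} is fixed from now on. Expansion at it identifies $\TT$ with $\dlog\cG$. In particular the forms in $\TT$ are closed.

Choose $N$ as in Lemma~\ref{lem_ord}(b), divisible by $q$, such that $y$ is defined over $E=\Q(\zeta_N)$ and $\psi^\ell y=\sigma_\ell y$ for $\ell\nmid N$. Let $\fm\subset R\otimes E$ be the ideal of $y$ and $\fv=\fm/\fm^2$. For $n\equiv1\pmod N$ the map $\psi^n$ acts on $\fv$ by an invertible operator $\rho(n)$. Choose $m$ as in Lemma~\ref{lem_ord}(a), with $b_q^m\equiv1\pmod N$. Put
\[
a=q^m,\qquad b_*=b_q^m.
\]
Then $\psi^a$ acts on $\fv$ by the scalar $a$.

\begin{lemma}\label{lem_kummer}
For $\omega\in\TT$ and $k\ge1$ there is $f_k\in O^\times$ with $\omega\equiv\dlog f_k\pmod{q^k}$. Its class in $\kappa^\times/\kappa^{\times q^k}$ is unique. These classes define an embedding $c:\TT\to\cO(\Ut)^\times\otimes\Z_q$.
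\end{lemma}

\begin{proof}
Let $\eta$ be a closed form with $\Phi\eta-\eta$ exact. Its reduction is fixed by $C$, hence logarithmic by Cartier's theorem. Write $\eta=\dlog f+q\eta'$. The form $(\Phi-1)\dlog f$ is exact, so $q(\Phi-1)\eta'=dh$ for some $h$. Then $h$ is a $q$-th power modulo $q$, say $h=\varphi(h_0)+qh_1$. With $\eta''=\eta'-dh_0$ we get
\[
\eta=\dlog(fe^{qh_0})+q\eta'',\qquad(\Phi-1)\eta''=d(h_0+h_1).
\]
Iteration gives $f_k$.

For uniqueness let $\mathcal B=\sum_{i\ge0}\Phi^i(dO)$. If $\sum_{i\le s}\Phi^idh_i$ is divisible by $q$, then applying $C^s$ shows that $h_s$ is a $q$-th power modulo $q$. So the last term lies in $q\mathcal B$, and by induction so does the sum. Now suppose $\dlog f\in\mathcal B$ modulo $q^k$. Its reduction is fixed by $C$ and killed by a power of $C$, so it is zero. Hence $f=g^q(1+qh)$, and $\dlog g\in\mathcal B$ modulo $q^{k-1}$. By induction $\bar f$ is a $q^k$-th power.

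The existence argument also works in the local ring of any prime divisor of $\Ut$. So the divisor of $\bar f_k$ on $\Ut$ is divisible by $q^k$. A normal variety over a finite field has finitely generated unit and class groups~\cite[Chapter 2, \S7]{La}. In particular the Tate module of the class group is zero, and the system $(\bar f_k)$ comes from $\cO(\Ut)^\times\otimes\Z_q$. This module is torsion-free, and $c(\omega)=0$ implies $\omega\in q\TT$. Hence $c$ is injective.
\end{proof}

We say that primes $n_i$ \emph{tend to} $b\in\Zh$ if they go to infinity and converge to $b$ in $\widehat\Z$. Such sequences exist by Dirichlet's theorem.

\begin{proposition}\label{prop_limit}
If primes $n_i$ tend to $b_*$, then $\rho(n_i)^{|\Delta|}\to a^{|\Delta|}$ in $\End(\fv)\otimes_\Q\Q_\ell$ for every prime $\ell\ne q$.
\end{proposition}

\begin{proof}
Let $n\equiv1\pmod N$. Then $\psi^n$ is an automorphism of the completed local ring $\cO$ of the base point at $q$, and it preserves $\TT$. The group $\Delta$ acts faithfully on $\TT/q$, so $\kappa$ is generated over $\F_q(U)$ by the coefficients of the forms in $\TT/q$. Thus $\psi^n$ preserves the subfield $\kappa$ of the fraction field of $\cO/q$. By \'etaleness it lifts to $O$, compatibly with its action on $\TT$. The map $c$ is equivariant by the uniqueness in Lemma~\ref{lem_kummer}.

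The group $\kappa^\times/\text{torsion}$ is free abelian. Let $\Gamma$ be its smallest saturated subgroup with $c(\TT)\subset\Gamma\otimes\Z_q$. This is a lattice of units on $\Ut$. It is stable under $\Delta$ and under $\psi^n$, which acts on it by an operator $A_n$. The assignment $A_n\mapsto\rho(n)$ extends to a map of the $\Q$-algebras they generate, because $\TT$ embeds in $\Gamma\otimes\Z_q$ and spans the cotangent space. It is therefore enough to show that each $\ell$-adic limit point $A$ of the $A_{n_i}$ lies in $a\Delta$.

Take $\xi\in\Hom(\Gamma,\Z/\ell^k)$. As $\Gamma$ is saturated, the Kummer cover given by its $\ell^k$-th roots is geometrically connected over the constant field of $\Ut$. By the Lang--Weil estimate there are a finite field $\F$ and $w\in\Ut(\F)$ such that evaluation at $w$, with values in $\F^\times/\F^{\times\ell^k}\cong\Z/\ell^k$, equals $\xi$.

Let $\tau$ be the Teichm\"uller lift of the image of $w$ in $U$. For large $i$ we have $\psi^{n_i}\tau=\sigma_{b_*}\tau=\psi^a\tau$, and this point reduces into $U$. So the rational self-map $\psi^{n_i}$ of $\Ut$ is defined at $w$, by normality. It takes $w$ to its image under the $a$-power Frobenius, up to some $\gamma\in\Delta$. This gives $\xi A_{n_i}=a\,\xi\gamma$.

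In the limit, each $\xi\in\Hom(\Gamma,\Q_\ell)$ satisfies $\xi A=a\,\xi\gamma$ for some $\gamma$. A vector space over $\Q_\ell$ is not a finite union of proper subspaces, so one $\gamma$ works for all $\xi$.
\end{proof}

\subsection{Linear coordinates}\label{subsec_lin}

The map $g=\psi^a$ acts on $\fm^k/\fm^{k+1}$ by $a^k$. So its $a$-eigenspace in the $\fm$-adic completion projects isomorphically onto $\fv$. We identify the two. A basis $u_1,\dots,u_d$ of $\fv$ then gives coordinates, the completion is $E[[u]]$, and maps commuting with $g$ preserve $\fv$.

These coordinates converge near $y$ at every place of $E$. At a finite place, rescale algebraic local parameters $t_i$ so that $g$ has integral coefficients. The eigenvector with linear term $t_i$ is congruent modulo $\fm^{n+1}$ to
\[
\prod_{k=2}^n\frac{g-a^k}{a-a^k}\ t_i,
\]
and the denominator has valuation $O(n)$. At a complex place, convergence is Poincar\'e's linearization theorem. The equation $x(au)=(gx)(u)$ then shows that every $x\in R$ is an \emph{entire} function of $u$.

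\subsection{The base point at other primes}

\begin{proposition}\label{prop_ord}
The base point $y$ is ordinary at almost all primes $\ell$.
\end{proposition}

\begin{proof}
Almost all $\ell$ are odd and prime to $N$, with $y$ integral at $\ell$ and $\cX$ smooth at $\bar y$. Being periodic under $\psi^\ell$, the point $y$ is then a Teichm\"uller point. We use the notation of Section~\ref{subsec_ord} at $\ell$ and put $K_0=W[1/\ell]$. Suppose $M\ne0$ in (\ref{eq_slope}).

\emph{Backward orbits.} The ring $\cO'=\cO/(z-1:z\in\cG)$ is a power series ring in at least one variable. The maps $\varphi$ and $\psi^n$, for $n\equiv1\pmod N$, act on it. A \emph{backward orbit} is a sequence of continuous maps $y_k:\cO'\to\fo$ with $y_0=y$ and $y_{k+1}\varphi=y_k$.

On $\cO'$ the map $\varphi$ is finite and flat of degree greater than one. It is unramified at $y$ after inverting $\ell$, since $\rho(\ell^s)$ is invertible when $\ell^s\equiv1\pmod N$. Hence some backward orbit has $y_1(I)\ne0$.

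A backward orbit is a map to $\fo$ from the completed direct limit of $\cO'$ along $\varphi$, which is the Witt ring of a perfect ring. So it corresponds to a $W$-linear $\varphi$-equivariant map $\theta:\cO'\to A_{\mathrm{inf}}$ with $y_k=\vartheta\varphi^{-k}\theta$, where $\vartheta:A_{\mathrm{inf}}\to\fo$ is Fontaine's map~\cite{Fo}. We will show that $\theta(I)=0$ for all $\theta$, a contradiction.

\emph{Periods.} We have $\theta(I)\subset\ker\vartheta$, an ideal that acquires divided powers in $A_{\mathrm{cris}}$. By (\ref{eq_phiI}) and induction, $\theta\varphi^k(I)\subset\ell^kA_{\mathrm{cris}}$. Fix a large $k$. Since linear coordinates converge near $y$, evaluation at $\theta\varphi^k$ gives a linear map
\[
e_\theta:\fv\otimes_EK_0\longrightarrow B_{\mathrm{cris}}
\]
commuting with $\varphi$. Let $\fv'$ be the quotient of $\fv\otimes_EK_0$ by the common kernel of all $e_\theta$.

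Let $H=\{b\in\Zh:b\equiv1\bmod N\}$, and let primes $n_i$ tend to $b\in H$. The $y_k$ restrict to torsion points of $R$. So for each $k$ we have $\psi^{n_i}y_k=\sigma_by_k$ on $R$ when $i$ is large. This defines an action $\theta\mapsto\theta_b$ of $H$ on backward orbits.

The $\psi^{n_i}$ are power series over a fixed finite extension of $\Z_\ell$, so each subsequence has a coefficientwise limit point $\psi$. It satisfies $\theta\psi=\theta_b$. Hence $\rho(n_i)$ converges on $\fv'$ to the operator $r(b)$ determined by
\[
e_{\theta_b}=e_\theta\circ r(b)\quad\text{for all }\theta.
\]
The map $r$ is a homomorphism and preserves the image of the lattice $I/I^2$. It is continuous, because the limit exists for every sequence of primes tending to $b$.

\emph{Weights.} By Proposition~\ref{prop_limit}, $r(b_*)^{|\Delta|}=a^{|\Delta|}$. The $\ell$-component of $b_*$ is $a$. By Lemma~\ref{lem_fin}, $r(b)=b$ for $b$ in the open subgroup of $\Z_\ell^\times\subset H$ topologically generated by some power of $a$. So an open subgroup of the inertia group at $\ell$ acts on the values of $e_\theta$ by the cyclotomic character.

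Let $\mathbf t\in B_{\mathrm{cris}}$ be the period of that character, so that $\varphi\mathbf t=\ell\mathbf t$. The invariants in $B_{\mathrm{cris}}$ of an open subgroup of inertia equal $K_0$, see~\cite{Fo}. Thus $e_\theta=\mathbf t\,e'$ for a $K_0$-valued functional $e'$ with $e'\Phi=\rF e'$. Such a functional vanishes on $M$, where $\Phi$ is topologically nilpotent.

For $z\in\cG$ we have $gz=z^a$, so $\log z$ is a linear coordinate. It is killed by $e_\theta$, as $z=1$ in $\cO'$. By (\ref{eq_slope}), $e_\theta=0$. The $t_i$ are convergent series in the linear coordinates without constant term, so $\theta\varphi^k(I)=0$. Since $A_{\mathrm{inf}}$ embeds in $B_{\mathrm{cris}}$ and $\varphi$ is bijective on it, $\theta(I)=0$.
\end{proof}

\subsection{Algebraicity}

\begin{lemma}\label{lem_alg}
Let $x\in E[[w_1,\dots,w_d]]$ be integral at the finite places outside a finite set $S$, and convergent near zero at the places in $S$. Suppose that the substitution $w_i=e^{u_i}-1$ makes $x$ entire at each complex place. Then $x$ is algebraic over $E(w)$.
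\end{lemma}

\begin{proof}
Constants $C_i$ and $c>0$ below depend only on $x$ and $E$. At the places in $S$ and at infinity, the degree $n$ coefficients of $x^j$ are bounded by $C_0^{n+j}$. Take integers $D\gg J\gg0$ and put $n_0=\lfloor cJ^{1/d}D\rfloor$. By Siegel's lemma there is a nonzero integer polynomial $Q(w,Y)$, of degree less than $D$ in each $w_i$ and less than $J$ in $Y$, with coefficients at most $C_1^{n_0}$, such that $Q(w,x)$ vanishes to order at least $n_0$.

Suppose $Q(w,x)\ne0$. Let $n\ge n_0$ be its order and $\gamma$ a nonzero coefficient of degree $n$. Then $\gamma$ is also a Taylor coefficient in the variables $u$. Bound it at infinity by Cauchy's inequality on the polydisc $|u_i|\le\varrho$, on $S$ by $C_0^{n+J}$, and elsewhere by $1$. The product formula gives
\[
\varrho^n\le C_2^n\,(e^\varrho+1)^{dD}\,B(\varrho,J),
\]
where the last factor does not depend on $D$. Take $\varrho=4C_2$, then $J$ so large that $(e^\varrho+1)^{dD}\le2^{n_0}$. The inequality fails as $D\to\infty$.
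\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_chart}]
For $\ell\nmid N$ the map $\Psi^\ell=\psi^\ell\otimes\sigma_\ell$ of $R\otimes E$ preserves $\fm$ and acts semilinearly on $\fv$. By Proposition~\ref{prop_ord} and Lemma~\ref{lem_ord}(a), the commuting operators $\varepsilon(\ell)=\Psi^\ell/\ell$ on $\fv$ have finite order for almost all $\ell$.

Extend $\varepsilon$ multiplicatively to products $n$ of these primes. If $n\equiv1\pmod N$, then $\varepsilon(n)=\rho(n)/n$ acts on $\TT$ with finite order and trivially modulo $q$. So $\varepsilon(n)=1$. Thus $\varepsilon$ is a semilinear action of $\Gal(E/\Q)$. By Hilbert's Theorem 90 we can choose the basis $u_i$ so that
\begin{equation}\label{eq_Psi}
\Psi^\ell(u_i)=\ell u_i\quad\text{for almost all }\ell.
\end{equation}

At almost all $\ell$ the linear terms of the $u_i$ form a $\Phi$-fixed basis of $I/I^2$. The corresponding elements of $\cG$ are $z_i=e^{u_i}$, since their logarithms are linear coordinates. So the $w_i=z_i-1$ are coordinates on $\cO$, and each $x\in R$ is an integral power series in $w$. By (\ref{eq_Psi}), each Galois conjugate of this series is obtained in the same way from another embedding $E\subset K_0$. Hence the series is integral at almost all places of $E$. By Section~\ref{subsec_lin} and Lemma~\ref{lem_alg}, $x$ is algebraic over $E(z)$.

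The entire function $x(u)$ therefore has finitely many translates under $2\pi i\Z^d$. After dividing the $u_i$ by an integer, the generators of $R$ become holomorphic functions of $z\in(\C^\times)^d$. A holomorphic algebraic function on the torus is a Laurent polynomial. Its coefficients lie in $E$ because its Taylor coefficients in $u$ do. This defines $\beta$. It is injective since the domain $R$ embeds in its completion $E[[u]]$, and (\ref{eq_Psi}) gives (\ref{eq_chart}).
\end{proof}

\section{The remaining primes}\label{sec_all}

\subsection{Charts}

Let $R$ again be any Adams ring. A \emph{chart} is a homomorphism $\beta:R\to\Qab[\Q^d]$ to the group algebra of $\Q^d$ that satisfies (\ref{eq_chart}) and has image of transcendence degree $d$. Put
\[
n*\beta=[n]^{-1}\circ\beta\circ\psi^n.
\]
This action commutes with the Galois action, and (\ref{eq_chart}) reads $\ell*\beta=\sigma_\ell\beta$.

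Choosing a lattice that contains all exponents, we view $\beta$ as a generically finite map $f_\beta:T\to\cX_{\overline\Q}$ from a torus. We will use the following observation.

\begin{quote}
$(\dagger)$ Suppose $t\in T$ lies in a finite fiber of $f_\beta$, and $\psi^\ell$ fixes $f_\beta(t)$ for a prime $\ell$ with $\ell*\beta=\beta$. Then $t$ has finite order, since all $t^{\ell^k}$ lie in that fiber.
\end{quote}

By Theorem~\ref{thm_chart}, a prime ideal of residue characteristic zero that is stable under almost all $\psi^\ell$ is the kernel of a chart.

This applies to a minimal prime $P$. Indeed, for almost all $\ell$ a dense open part of the nonempty fiber $V(P)_{\F_\ell}$ misses the other components of $\cX$. The Teichm\"uller lifts of its points lie on $V(P)$. They are dense there, because their closure is flat over $\Z$ and has a fiber of full dimension. As $\psi^\ell$ takes them to Galois conjugates, it preserves $V(P)$.

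\begin{proposition}\label{prop_finite}
Let $\beta$ be a chart and $p$ a prime that is not invertible in $\beta(R)$. Then the set $\{p^k*\beta\}_{k\ge0}$ is finite.
\end{proposition}

\begin{proof}
Let $Z_k=V(\ker\beta\psi^{p^k})$. The closure of $\bigcup_{k\ge k_0}Z_k$ does not depend on $k_0$ when $k_0$ is large. The map $\psi^p$ is dominant on this closure, so it permutes the irreducible components. Let $Z$ be one of them. The $Z_k$ contained in $Z$ are dense in it. Hence $Z$ has a nonempty fiber at $p$ and is stable under almost all $\psi^\ell$. Let $\gamma$ be a chart with $V(\ker\gamma)=Z$.

Each $\overline\F_p$-point of $Z$ lifts to $Z(\fo)$. A power of $\psi^p$ preserves $Z$, so by Lemma~\ref{lem_teich}(b) the lift can be taken to be a Teichm\"uller point. Such points are thus dense in $Z$. They and their Galois conjugates satisfy
\[
\psi^p\tau=\sigma_{b_p}\tau,\qquad\sigma_c\tau=\tau\quad\text{for }c\in1+p\Z_p\subset\Zh.
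\]
So, for a dense set of $t$ in the torus of $\gamma$, the point $\tau=f_\gamma(t)$ is a torsion point with these properties and has a fiber of bounded finite size. By $(\dagger)$, $t$ has finite order.

Write $t=t_0t'$, with $t_0$ of $p$-power order and $t'$ of order prime to $p$. For all $c\in1+p\Z_p$ fixing $\gamma$, the points $t_0^ct'$ lie in one fiber. So $t_0$ has bounded order, and we may assume it constant. We have $\psi^pf_\gamma(t_0t')=f_{\sigma_{b_p}\gamma}(t_0t'^p)$ for a dense set of $t'$, hence for all $t'$. The translate of $\gamma$ by $t_0$ is again a chart. Replacing $\gamma$ by it, we get
\begin{equation}\label{eq_good}
p*\gamma=\sigma_{b_p}\gamma.
\end{equation}

Choose $k$ and replace $\gamma$ by a conjugate so that, for $\beta'=p^k*\beta$, a general value of $f_{\beta'}$ has a finite nonempty fiber under $f_\gamma$. This is possible because the $Z_k$ are dense in $Z$. For a general $t$ of finite order, $f_{\beta'}(t)=f_\gamma(s)$ with $s$ of finite order, by $(\dagger)$.

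By Laurent's theorem~\cite{Lau}, the Zariski closure of a set of points of finite order in a torus is a finite union of torsion translates of subtori. Apply it to the pairs $(t,s)$. One of the translates projects onto the first factor. So there are an integer $e\ge1$, a homomorphism of tori $h$ and a point $s_0$ of finite order with $f_{\beta'}(t^e)=f_\gamma(s_0h(t))$. By (\ref{eq_good}),
\[
f_{p^j*\beta'}(t^e)=f_{\sigma_{b_p}^j\gamma}\bigl(s_0^{p^j}h(t)\bigr).
\]
Only finitely many maps occur on the right.
\end{proof}

\begin{proposition}\label{prop_int}
Under the same assumptions, all coefficients of all elements of $\beta(R)$ are integral at $p$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop_finite}, all $p^j*\beta$ take values in one Laurent polynomial ring $E[z_1^{\pm1},\dots,z_d^{\pm1}]$ over a cyclotomic field. Let $L$ be its fraction field. Choose a discrete valuation $v$ of $L$, with $v(p)=1$, centered at a generic point of $\Spec\beta(R)/p$.

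Put $v_j=v\circ[p^j]$. Since $\psi^p$ lifts Frobenius, the image of $(p^j*\beta)(R)$ in the residue field of $v_j$ has transcendence degree $d$. So $L$ is finite over the fraction field of this ring, and $v_j$ is centered at a generic point of its fiber at $p$. There are finitely many such rings and valuations. Hence some $v'=v_i$ satisfies $v'\circ[r]=v'$ for a power $r>1$ of $p$. In particular $v'(z_1)=\dots=v'(z_d)=0$.

We claim that the residues of the $z_i$ are algebraically independent. Say those of $z_1,\dots,z_s$ form a maximal independent set. Extend $v'$ to $\overline L$, and let $L_1\subset\overline L$ be the algebraic closure of $E(z_1,\dots,z_s)$. Its residue field has transcendence degree $s$. Choose $z_i'\in L_1$ with the same residues as the $z_i$.

For a nonzero Laurent polynomial $g$, the valuation of $g(z^{r^k})-g(z'^{r^k})$ goes to infinity with $k$, while that of $g(z^{r^k})$ is constant. So for each $v'$-unit $h\in L$, the residue of $[r^k]h$ lies in the residue field of $L_1$ when $k$ is large. But $[r^k]$ induces an injective endomorphism of the residue field of $v'$, which has transcendence degree $d$. Therefore $s=d$.

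The same independence follows for $v$. Thus $v$ of a Laurent polynomial is the least valuation of its coefficients. So the coefficients of $\beta(R)$ are integral at one place above $p$. By (\ref{eq_chart}) the set of these coefficients is Galois stable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_rat}}

A minimal prime is associated, so the additive group of $R/P$ embeds in $R$ and is free. Hence no prime is invertible in $R/P$. Let $\beta$ be a chart with kernel $P$. Almost all primes act on $\beta$ through a finite Galois group. By Propositions~\ref{prop_finite} and~\ref{prop_int}, the set $\Sigma=\{n*\beta\}_{n\ge1}$ is finite and Galois stable, and all coefficients of its members are algebraic integers.

Consider the finite \'etale $\Q$-algebra of Galois equivariant functions $c:\Sigma\to\Qab$, with $(\psi^nc)(\beta')=c(n*\beta')$. For $x\in R$ and a monomial $\chi$, let $c_{x,\chi}(\beta')$ be the coefficient of $\chi$ in $\beta'(x)$. These functions generate a subring $B$, finite over $\Z$. We have $\psi^\ell c_{x,\chi}=c_{\psi^\ell x,\chi^\ell}$. The map $x\mapsto\sum c_{x,\chi}\chi$ is a ring homomorphism to $B[\Q^d]$. It follows that $\psi^\ell$ preserves $B$ and lifts Frobenius on it for every non-exceptional $\ell$.

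Suppose there is no exceptional prime. Borger and de Smit~\cite{BdS} proved that a reduced $\lambda$-ring finite over $\Z$ is a $\lambda$-subring of a power of $\Z[z]/(z^r-1)$, where $\psi^n(z)=z^n$. Evaluation at $\beta$ extends to that larger ring. So each $c\in B$ satisfies
\begin{equation}\label{eq_bds}
c(n*\beta)=\sum_\zeta m_\zeta\,\zeta^n,\qquad m_\zeta\in\Z,
\end{equation}
a finite sum over roots of unity.

If $p$ is exceptional, (\ref{eq_bds}) still holds for $p\nmid n$. To see this, note that $\Zh$ acts on $B$, through the $\psi^\ell$. Its subgroup $\Z_p^\times$ acts through some $(\Z/p^s)^\times$. Let $B'$ consist of the elements of $B\otimes\Z[\zeta_{p^s},1/p]$ that are integral over $\Z$ and fixed by the diagonal action of $\Z_p^\times$. At $p$ this is a maximal order in an unramified algebra. So $B'$ is a $\lambda$-ring, with Frobenius lifts $\sigma_{b_p}$ at $p$ and $\psi^\ell\otimes\sigma_\ell$ elsewhere. Moreover $B\subset B'\otimes\Z[\zeta_{p^s}]$. This holds away from $p$ by Galois descent, and at $p$ because the right side is a maximal order there. Now apply the previous paragraph to $B'$.

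Finally, $\beta(\psi^nx)=\sum_\chi c_{x,\chi}(n*\beta)\,\chi^n$. By (\ref{eq_bds}) this is a fixed integer combination of the powers $(\zeta\chi)^n$, which is (\ref{eq_rat}). \qed

\section{Tensor categories}\label{sec_cat}

\subsection{Moderate growth}\label{subsec_mod}

Let $K(\cC)$ be finitely generated, with $\cC$ Frobenius exact if $\kk$ has characteristic $p>0$. Apply Theorem~\ref{thm_rat} to the Adams ring of Section~\ref{subsec_K} and to $x=[X]$.

A Schur function $s_\lambda$, evaluated on the power sums (\ref{eq_rat}), vanishes once $\lambda$ contains a large enough square~\cite{BR}. There are finitely many minimal primes, so one square works for all of them. Take $\lambda$ containing it, and in characteristic $p$ take $\lambda$ to be a $p$-core. By (\ref{eq_schur}) the class $[S_\lambda X]$ is nilpotent. Tensor powers of a nonzero rigid object are nonzero, so
\[
S_\lambda X=0.
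\]

In characteristic zero, $\cC$ is then super-Tannakian by~\cite{De}. In characteristic $p$ the map $\kk S_n\to\End(X^{\otimes n})$ fails to be injective for $n=|\lambda|$. By~\cite[Section 4]{CEO} this implies that $X$ has moderate growth. The main theorem of~\cite{CEO} now gives Theorem~\ref{thm_p}.

\subsection{Odd elements are nilpotent}

From here on $\kk$ has characteristic zero. Let $K(\cC)$ be finitely generated. Choose finitely many simple objects whose classes generate it, and let $V$ be their sum. The tensor subcategory $\cC'$ generated by $V$ contains all simple objects of $\cC$. We have $\cC'\cong\Rep(G,z)$ for an algebraic supergroup $G\subset GL(V)$. Let $G_0$ be the underlying algebraic group and $\fg=\fg_0\oplus\fg_1$ the Lie superalgebra. By Clifford's argument $V$ is semisimple over $\fg$.

\begin{lemma}\label{lem_nil}
Every $x\in\fg_1$ acts nilpotently on $V$.
\end{lemma}

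\begin{proof}
Otherwise the semisimple part $h$ of $[x,x]$ is nonzero. The smallest subgroup $T\subset G_0$ whose Lie algebra contains $h$ is a torus. It centralizes $x$, and its nontrivial characters have nonzero derivative along $h$. So in any representation, $x$ is an invertible odd operator on each nontrivial weight space of $T$. These spaces thus have even total dimension.

Let $\mathrm{ch}:K(\cC)\to\Z[\widehat T]$ be the character that ignores parity. It commutes with $\psi^n$ for odd $n$. Its image lies in $\Z+2\Z[\widehat T]$, but not in $\Z$, as $V$ is faithful. Let $e\ge1$ be maximal such that the image lies in $\Z+2^e\Z[\widehat T]$.

Write the images of the generators as $m_i+2^ea_i$, with $m_i\in\Z$ and $a_i$ without constant term. The ring they generate lies in
\[
\Z+2^e\sum_i\Z a_i+2^{e+1}\Z[\widehat T].
\]
Some $a_i$ is nonzero modulo $2$. For large odd $n$ the element $\psi^n(m_i+2^ea_i)=m_i+2^e[n]a_i$ lies outside this group, a contradiction.
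\end{proof}

\begin{lemma}\label{lem_lie}
Let $\fg\subset\mathfrak{gl}(V)$ be a Lie superalgebra that acts semisimply and whose odd elements are nilpotent. Then $\fg$ is a direct sum of an even center $\fz$ acting semisimply, simple Lie algebras, and superalgebras $\mathfrak{osp}(1|2m)$.
\end{lemma}

\begin{proof}
Let $\fn$ be a nilpotent ideal and $L$ a simple summand of $V$. The generalized weight spaces of $\fn_0$ are $\fg$-stable, so each element of $\fn_0$ has a single eigenvalue on $L$. The ordinary trace $\tr_L$ vanishes on $[\fg_0,\fg_0]$. It vanishes on $[\fg_1,\fg_1]$ by polarization of $\tr_L(x^2)=0$. Hence $(\fn_0\cap\ker\tr_L)\oplus\fn_1$ is an ideal, and its homogeneous elements are nilpotent on $L$. By Engel's theorem it kills $L$. So $\fn$ is even and acts by scalars on each $L$. Thus $\fz$ is as claimed, and $\fg/\fz$ has no nonzero abelian ideals.

We use the structure theorem for such superalgebras, see~\cite[Theorem 6]{Kac} and~\cite{Ch}. They lie between a sum $\bigoplus S_i\otimes\Lambda(n_i)$ and its algebra of derivations, with $S_i$ simple and $\Lambda(n_i)$ exterior algebras. Moreover, the induced derivations of $\Lambda(n_i)$ preserve no nontrivial ideal.

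Suppose $n_i>0$. Then some odd $x$ induces a derivation taking a generator $\xi$ to $1$ modulo the augmentation ideal. By Engel's theorem $S_i$ has an even element $s$ with $\mathrm{ad}\,s$ not nilpotent. The odd element $x'=s\otimes\xi$ has $[x',x']=0$. So $[x',x]$ is the value at $t=0$ of the ad-nilpotent elements $[x'+tx,x'+tx]/2t$, and is ad-nilpotent. But it equals $\pm s$ modulo the augmentation ideal. Hence all $n_i=0$.

In Kac's list~\cite{Kac}, each simple superalgebra other than a Lie algebra or $\mathfrak{osp}(1|2m)$ has an odd element that is not ad-nilpotent:
\begin{itemize}
\item for the basic classical types, a sum of dual root vectors for opposite isotropic roots;
\item for types $P$ and $Q$, a sum of odd vectors of weights $\pm(\epsilon_1+\epsilon_2)$, respectively $\pm(\epsilon_1-\epsilon_2)$;
\item for types $W$ and $S$, the field $\partial_1+\xi_1(\xi_2\partial_2-\xi_3\partial_3)$, and for $\widetilde S$ the same with $\partial_1$ replaced by $(1+\xi_1\cdots\xi_n)\partial_1$;
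\item for type $H$, the field with Hamiltonian $\xi_1+\xi_1\xi_2\xi_3$, in orthonormal coordinates.
\end{itemize}
So each $S_i$ is a Lie algebra or $\mathfrak{osp}(1|2m)$. These have only inner derivations, whence $\fg/\fz=\bigoplus S_i$. All finite-dimensional modules of this sum are semisimple~\cite{DH}, so the central extension splits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_zero}}

Assume (1). By Lemmas~\ref{lem_nil} and~\ref{lem_lie} and by~\cite{DH}, all mixed tensor powers of $V$ are semisimple over $\fg$. They are semisimple over $G$ by averaging over the finite group of components. So $\cC'$ is semisimple and consists exactly of the semisimple objects of $\cC$. This is (2). Section~\ref{subsec_mod} shows that $\cC$ is super-Tannakian.

Assume (2), so that $K(\cC)=K(\Rep(G,z))$. The identity component of $G$ is a product of a reductive group and connected supergroups of type $OSp(1|2m)$, see~\cite{We}. Choose a Borel subgroup of $G_0$ and a maximal torus in it, and let $N\subset G_0$ be the normalizer of this pair.

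The algebras $\mathfrak{osp}(1|2m)$ and $\mathfrak{sp}(2m)$ have the same Cartan subalgebra and the same dominant weights. Passing to highest vectors therefore identifies both the simple objects of $\Rep(G,z)$ and those of $\Rep(G_0)$ with the simple $N$-modules whose weights are dominant. Restriction to $G_0$ is unitriangular in these bases. Hence $K(\cC)\cong K(\Rep(G_0))$. As $G_0$ is reductive, this is the representation ring of a compact Lie group, which is finitely generated by Segal's theorem~\cite{Se}. \qed

\section{Tensor envelopes of topological theories}\label{sec_env}

Let $\alpha$ be a multiplicative $\kk$-valued invariant of closed manifolds of some fixed dimension, with finite-dimensional state spaces. As in~\cite{KOK}, the category $\env$ is obtained from the linearized cobordism category by evaluating closed components via $\alpha$, killing negligible morphisms, and taking the additive Karoubi envelope. We do not assume that $\alpha$ has an abelian realization.

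\begin{corollary}
In characteristic zero, the split Grothendieck ring of $\env$ is finitely generated iff $\env\cong\Rep(G,z)$ for a linearly reductive algebraic supergroup $G$. In that case $\alpha$ is the partition function of a TQFT with values in finite-dimensional super vector spaces.
\end{corollary}

\begin{proof}
The split Grothendieck ring is a $\lambda$-ring, free over $\Z$ by the Krull--Schmidt theorem. If it is finitely generated, the argument of Section~\ref{subsec_mod} shows that each object $X$ is killed by some $S_\lambda$.

Suppose a nilpotent $f\in\End(X)$ has nonzero trace. Replacing $f$ by a power, we may assume $\tr f\ne0$ and $\tr f^j=0$ for $j\ge2$. Let $e_\lambda\in\kk S_n$ be the central idempotent of $\lambda$. Only the identity permutation contributes to $\tr(e_\lambda f^{\otimes n})$, so this trace is nonzero. That contradicts $S_\lambda X=0$.

So nilpotent endomorphisms have trace zero, and then the quotient by negligible morphisms is semisimple~\cite[Section 2]{EO2}. This quotient is $\env$ itself. Theorem~\ref{thm_zero} gives both implications. The TQFT is the composite of the canonical functor to $\env$ with the fiber functor.
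\end{proof}

\begin{example}
For surfaces, let $\alpha_g$ be the value of $\alpha$ in genus $g$. The description of the envelopes in~\cite{KOK} shows that the corollary applies exactly when
\[
\sum_{g\ge0}\alpha_gT^g=r_0+r_1T+\sum_i\frac{p_i}{1-\gamma_iT},\qquad r_1\in\Z,\quad p_i\gamma_i\in\Z_{>0},
\]
with distinct $\gamma_i$. For every other rational function the split Grothendieck ring of the envelope needs infinitely many generators.
\end{example}

\end{document}
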